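\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\OPT{\mathrm{OPT}}
\def\LP{\mathrm{LP}}
\def\Poi{\mathrm{Poi}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\begin{document}
\title{\textbf{\Large The Adaptivity Gap of Stochastic Scheduling\\
via Information Relaxation Dual Bounds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A list policy schedules jobs with random processing times by fixing their order in advance and starting the next job whenever a machine is free. An optimal policy may instead revise the order as it observes the jobs. For expected total completion time with $n$ jobs on $m$ identical machines, the worst-case ratio between the two was known to be $O(\log^2 n+m\log n)$, and to be $\Omega(\log n)$ when $m=2$. In this paper, we show that the ratio is
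\[
\Theta\Bigl(\frac{\log n}{m}+\log\log n\Bigr)\qquad\text{for } 2\le m\le n^{1/3}.
\]
The upper bound holds for every $m\ge2$, allows weights and release dates, and needs no assumption on the variances. It is attained by a randomized polynomial-time algorithm. This answers the question of whether the approximation ratio must grow with either the variability of the jobs or the number of machines. The proof uses one \emph{information relaxation} bound for each time scale to identify the few scales against which a list must be protected.
\end{abstract}

\section{Introduction}
Minimizing the expected total weighted completion time of $n$ independent random jobs on $m$ identical machines is a basic problem of stochastic scheduling. On one machine without release dates, it is optimal to sort the jobs by weight over expected processing time \citep{Rothkopf}. On several machines, computing the optimal cost is \#P-hard \citep{MPUZ}, and research has concentrated on approximation.

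Most guarantees depend on a bound $\Delta$ on the squared coefficients of variation. \citet{MSU} obtained a ratio linear in $\Delta$, and \citet{ASV} recently improved this to $O(\sqrt\Delta)$ for $\Delta\ge1$. Dependence on $\Delta$ is unavoidable for fixed assignments of jobs to machines \citep{SSU} and for index rules \citep{EFMM}.

Much less is known when $\Delta$ is unrestricted. For unit weights, \citet{IMP} gave a list policy with ratio $O(\log^2n+m\log n)$. They obtained a constant ratio for $m=\Omega(\log n)$ only by using extra machines. \citet{GMZ} asked whether the barriers in $\Delta$ and in $m$ can both be broken. They achieved $\sqrt m\,\mathrm{polylog}(n)$ for Bernoulli jobs, which have one nonzero size each, and left a ratio sublinear in $m$ open for general distributions. Bernoulli jobs now have a quasi-polynomial approximation scheme \citep{Hwang}, following work of \citet{AHSU}. Our \emph{first question} concerns the general case: is there a polylogarithmic ratio for all distributions and all $m$?

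The \emph{second question} is structural: how much is lost by fixing the order in advance? \citet{Hwang} showed that the loss can be $\Omega(\log n)$ on two machines. This left a factor of $\log n$ undetermined for $m=2$, and a much larger factor for large $m$.

We answer both questions with the help of information relaxation. In tree search, \citet{JAP} compare the value of a current solution with penalized perfect information bounds, in the sense of \citet{BSS}, and expand a branch only if its bound promises an improvement. Our analysis has a similar test for time scales, with bounds that can be evaluated without sampling. Penalized relaxations were applied to this scheduling problem by \citet{BB}, and the independence property behind them was already used by \citet{MSU}. Our penalties differ in that they act on the event that a job is long at a given scale. The results are the following.
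\begin{itemize}
\item We give a randomized polynomial-time algorithm whose list policy costs $O((\log n)/m+\log\log n)$ times the adaptive optimum (Theorem~\ref{thm:upper}). The ratio is $O(\log n)$ for all $m$ and $O(\log\log n)$ for $m\ge\log n$. No extra machines are used.
\item We prove a matching lower bound for list policies whenever $2\le m\le n^{1/3}$ (Theorem~\ref{thm:lower}). It holds for Bernoulli jobs with unit weights, and extends the two-machine construction of \citet{Hwang}.
\end{itemize}

Section~\ref{sec:prelim} sets up the model and the dual bound. Sections~\ref{sec:alg} and~\ref{sec:analysis} describe and analyze the algorithm, Section~\ref{sec:lower} gives the lower bound, and Section~\ref{sec:conc} concludes. Proofs not given in the text appear in full in Appendix~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $2\le m<n$, all constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and
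\[
\Lambda=\Lambda(n,m)=\frac{\ln n}{m}+\ln\ln n .
\]

\subsection{Mathematical Model}
Job $j\in\{1,\dots,n\}$ has a weight $w_j>0$, a release date $r_j\ge0$ and a processing time $X_j\ge0$ with $\E X_j>0$. The $X_j$ are independent and finitely supported. For statements about running time, all data are rational and listed explicitly. For $t>0$, put
\[
p_j(t)=\P(X_j\ge t),\qquad q_j(t)=\E\min\{X_j/t,1\}\ \ge\ p_j(t).
\]
A \emph{cell} is an interval $(x,x']$ between consecutive elements of the set formed by $0$ and all support points. Every $p_j$ is constant on each cell.

A \emph{policy} starts released jobs one at a time on free machines, without preemption. It may idle, toss coins and use everything observed so far. Several jobs may be started in succession at one instant, and a job with $X_j=0$ completes at once. If $S_j$ is the start time and $C_j=S_j+X_j$, the cost of the policy is $\sum_jw_j\E C_j$. Let $\OPT$ be the infimum of the cost. Our upper bound uses only the following consequence of nonanticipativity.
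\begin{quote}
(NA) The time $S_j$ and the sequence of jobs preceding $j$ on its machine are determined by the policy's coins and $(X_i)_{i\ne j}$.
\end{quote}
It therefore also holds against policies that learn $X_j$ as soon as they start $j$.

\subsection{List Policies and Blocking}
A \emph{list policy} starts the jobs in an order fixed in advance, each as early as possible subject to that order. The \emph{adaptivity gap} $\mathrm{Gap}(n,m)$ is the supremum of the best list cost divided by $\OPT$, over instances with at most $n$ jobs on $m$ machines.

A list stalls until time $t$ once it has started $m$ jobs of length at least $t$. We measure this risk by the Poisson tail and its logarithmic derivative,
\[
Q(u)=\P(\Poi(u)\ge m),\qquad h(u)=Q'(u)/Q(u).
\]
Let $u_0=m-1-\sqrt{(m-1)/2}$. For $0<\eta\le1/256$, let $u_\eta=Q^{-1}(\eta)$.

\begin{lemma}\label{lem:Q}
The following statements hold.
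\begin{enumerate}[label=(\roman*)]
\item $Q$ is convex on $[0,m-1]$, $0\le Q'\le1$, and $Q(u)\le u^2/2$. The function $h$ is decreasing, so $Q(u')\le Q(u)e^{(u'-u)h(u)}$ for $u>0$ and $u'\ge0$. For $0<u\le u_0$, we have $\max\{1,m-1-u\}\le uh(u)\le m$.
\item $Q(u_0)\ge1/64$, and $Q^{2/3}$ is convex on $[0,u_0]$. Hence $hQ^{2/3}$ is nondecreasing on $(0,u_0]$, and for $0<u\le u_0$ and $0\le\delta\le u$,
\begin{equation}\label{eq:tangent}
\bigl(Q(u-\delta)/Q(u)\bigr)^{2/3}\ge1-\tfrac23\,\delta h(u).
\end{equation}
\item With $\ell=\ln\ln(1/\eta)+\ln(1/\eta)/m$, we have
$\ell/2-O(1)\le\ln\bigl(h(u_\eta)/h(u_0)\bigr)\le\ell+O(1)$.
\item For every measurable $f:(0,\infty)\to[0,m]$,
\[
\int_0^\infty Q\Bigl(\frac1t\int_0^tf(s)\,ds\Bigr)dt\le O(1)\int_0^\infty Q(f(t))\,dt .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The calculations are in Appendix~\ref{sec:proofs}.
\end{proof}

We also use two classical facts about a finite sum $Z$ of independent Bernoulli variables.
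\begin{enumerate}[label=(F\arabic*)]
\item If $\E Z\le m-1$, then $\P(Z\ge m)\le Q(\E Z)$. Indeed, \citet{Hoeffding} shows that in this range the tail is at most that of the binomial law with the same mean and number of trials. Add trials of probability zero and pass to the limit.
\item If $k$ is an integer and $\E Z\ge k$, then $\P(Z\ge k)\ge1/2$. This follows because an integer mean of such a sum is also a median \citep{JS}. In the limit, $\P(\Poi(k)\ge k)\ge1/2$.
\end{enumerate}

\subsection{Information Relaxation Bounds}
A \emph{reserve} is a vector $v\in[0,1]^n$, where $v_j$ is read as the probability of holding job $j$ back. Its weight is $w\cdot v$, and the expected number of jobs of length at least $t$ outside it is
\[
\mu_t(v)=\sum\nolimits_j(1-v_j)\,p_j(t).
\]
For a weight budget $\rho\ge0$, define
\[
a_t(\rho)=\min\{\mu_t(v):v\in[0,1]^n,\ w\cdot v\le\rho\},\qquad
H(\rho)=\int_0^\infty Q(a_t(\rho))\,dt .
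\]
The function $H$ is finite, continuous and nonincreasing. It is optimistic because each scale $t$ may choose its own reserve.

\begin{proposition}[Dual Bound]\label{prop:dual}
It holds that $\int_0^\infty H(\rho)\,d\rho\le\OPT$.
\end{proposition}
\begin{proof}
Fix a policy and $t>0$. Write $p_j=p_j(t)$, and omit jobs with $p_j=0$ from all sums. By (NA), the penalty
\[
z_t=\sum\nolimits_jw_j\bigl(\ind{X_j\ge t}/p_j-1\bigr)\ind{S_j\ge t}
\]
has mean zero. Adding it to $\sum_jw_j\ind{S_j\ge t}$ gives $\sum_j(w_j/p_j)\ind{X_j\ge t,\,S_j\ge t}$. Even with perfect information, at most $m$ jobs of length at least $t$ can start before time $t$. Therefore, with $N_\lambda=|\{j:X_j\ge t,\ w_j/p_j>\lambda\}|$,
\begin{equation}\label{eq:inner}
\sum\nolimits_jw_j\P(S_j\ge t)\ge\int_0^\infty\E(N_\lambda-m)^+\,d\lambda .
\end{equation}

A Bernoulli variable $B$ and a Poisson variable $Y$, both of mean $p$, can be coupled so that $Y\ge1$ implies $B=1$. Then $\E(Y-B)^+=p-1+e^{-p}\le p^2$. Also $\E(\Poi(u)-m)^+=\int_0^uQ$. It follows that
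\[
\E(N_\lambda-m)^+\ge\int_0^{\E N_\lambda}Q(u)\,du-\sum_{j:\,w_j/p_j>\lambda}p_j^2 .
\]
The last sum integrates over $\lambda$ to $\sum_jw_jp_j$.

To integrate the other term, lay the jobs along $[0,M]$, where $M=\sum_jp_j$, as intervals of length $p_j$ in decreasing order of $w_j/p_j$. Let $\lambda(u)$ be the ratio at position $u$. By Fubini's theorem the integral is $\int_0^MQ(u)\lambda(u)\,du$. An optimal reserve removes mass from the right end, so $a_t(\rho)=u$ when $\rho=\int_u^M\lambda$. This substitution and \eqref{eq:inner} give
\[
\int_0^\infty Q(a_t(\rho))\,d\rho\le\sum\nolimits_jw_j\bigl[\P(S_j\ge t)+\P(X_j\ge t)\bigr].
\]
Integrating over $t$ proves the claim.
\end{proof}

\section{The List Scheduling Algorithm}\label{sec:alg}
The algorithm assigns each job a random \emph{level}, which serves as a target start time, and sorts the jobs by level. Independent rounding of time-indexed programs is standard in this area \citep{IMP,SSU}. Our program adds a constraint on the risk that all machines are blocked.

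\subsection{The Risk Function}
In this section and the next, $\eta=1/(256n^2)$ and $Q_\eta(u)=Q(u)\ind{Q(u)>\eta}$. Take the tangents to $Q$ on a grid of spacing $\eta/4$ in $[0,m-1]$ and lower each by $3\eta/2$. Round their coefficients to rationals, keeping the slopes in $[0,1]$ and moving each line by at most $\eta/4$ on $[0,m]$. Let $\psi$ be the maximum of zero and these $O(n^3)$ lines.

By Lemma~\ref{lem:Q}(i), $Q-2\eta\le\psi\le(Q-\eta)^+$ on $[0,m-1]$. On $[m-1,m]$ we then have $1/128\le\psi\le2$ and $Q\ge1/64$. Consequently,
\begin{equation}\label{eq:psi}
\psi\le128\,Q_\eta\quad\text{and}\quad Q\le128\,\psi+2\eta\qquad\text{on }[0,m].
\end{equation}

\subsection{The Linear Program}
Let $T$ be the least power of two that exceeds every support point and exceeds $\max_jr_j+\sum_j\E X_j$. The levels are the numbers $2^i$, $i\in\mathbb Z$, in $[\min_j\E X_j,\,T]$. The variable $x_{j\theta}\ge0$ is the probability that job $j$ receives level $\theta$. We write $x_{j,<\theta}$ and $x_{j,\le\theta}$ for partial sums over levels, and $\nu_\theta(t)=\sum_jx_{j,\le\theta}\,p_j(t)$. Let $\LP$ be the minimum of $\sum_{j,\theta}w_j\theta x_{j\theta}$ subject to
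\begin{align}
&\sum\nolimits_\theta x_{j\theta}=1,\qquad x_{j\theta}=0\ \text{ if }\theta<r_j+\E X_j,&&\text{for all }j,\label{eq:assign}\\
&\sum\nolimits_j\bigl[x_{j\theta}\,q_j(\theta)+x_{j,<\theta}\,p_j(\theta)\bigr]\le m,&&\text{for all }\theta,\label{eq:load}\\
&\int_\theta^\infty\psi(\nu_\theta(t))\,dt\le\theta,&&\text{for all }\theta.\label{eq:risk}
\end{align}
Constraint \eqref{eq:load} leaves room for the work of level $\theta$ next to the long jobs of earlier levels. It implies $\nu_\theta(t)\le m$ for $t\ge\theta$. Constraint \eqref{eq:risk} limits the expected duration of a complete blockage. Its integral is a finite sum over cells, so one auxiliary variable per level and cell gives a linear program of polynomial size.

\begin{center}
\fbox{\parbox{0.9\textwidth}{
\textbf{Algorithm 1: Risk-Constrained List Scheduling}
\begin{enumerate}[itemsep=0pt,topsep=3pt]
\item Compute an optimal solution $x$ of \eqref{eq:assign}--\eqref{eq:risk}.
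\item Independently for each job $j$, draw a level $L_j$ with $\P(L_j=\theta)=x_{j\theta}$.
\item Output the jobs in nondecreasing order of level, with ties broken by index.
\end{enumerate}}}
\end{center}

\begin{example}[The Need for a Risk Constraint]
Take unit weights, no release dates, and jobs of length $1$ with probability $(m-1)/n$ and $0$ otherwise. Constraints \eqref{eq:assign} and \eqref{eq:load} allow every job at the lowest level, with objective value at most $2m$. Proposition~\ref{prop:dual}, however, gives $\OPT\ge\frac n{m-1}\int_0^{m-1}Q$, which is linear in $n$ for fixed $m$. Expected loads alone miss almost all of the cost.
\end{example}

\section{Analysis of the Approximation Ratio}\label{sec:analysis}
We first show that rounding loses only a constant factor.

\begin{lemma}\label{lem:round}
For any feasible $x$, the list produced by steps 2 and 3 satisfies $\E C_j=O(\E L_j)$ for every job $j$.
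\end{lemma}
\begin{proof}[Sketch of Proof]
The delay added at a level is bounded in terms of truncated processing times. Their expectations are running averages of tail probabilities, so Lemma~\ref{lem:Q}(iv) reduces the bound to \eqref{eq:risk}. The complete argument is in Appendix~\ref{sec:proofs}.
\end{proof}

It remains to bound $\LP$. The dual bound lets each scale choose its own reserve, whereas a list needs one reserve that serves all scales. The next lemma bounds the price of this requirement. Define
\[
\Phi(v)=\int_0^\infty Q_\eta(\mu_t(v))\,dt,\qquad
B(\rho)=\sum_{i\ge0}4^{-i}H(2^{-i}\rho),\qquad
K=1+\Bigl\lfloor\log_2\frac{h(u_\eta)}{h(u_0)}\Bigr\rfloor .
\]
By Lemma~\ref{lem:Q}(iii), $K=O(\Lambda)$.

\begin{lemma}\label{lem:reserve}
For every $\rho>0$ there is a reserve $v$ with $w\cdot v\le14(K+1)\rho$ and $\Phi(v)\le256\,B(\rho)$.
\end{lemma}
\begin{proof}[Sketch of Proof]
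Grow the reserve in rounds, ignoring each scale whose current risk is not much larger than its dual bound. Group the other scales by the size of $h$. A job that is long at one scale is long at all smaller scales, so expanding the reserve for one scale per group improves the whole group. Appendix~\ref{sec:proofs} carries this out.
\end{proof}

\begin{lemma}\label{lem:lp}
The linear program is feasible, and $\LP=O(K)\,\OPT$.
\end{lemma}
\begin{proof}[Sketch of Proof]
Lemma~\ref{lem:reserve} and Proposition~\ref{prop:dual} give lower limits on the levels that enforce \eqref{eq:risk}. We then raise the levels along the machines of a near-optimal policy to enforce \eqref{eq:load}. The construction is in Appendix~\ref{sec:proofs}.
\end{proof}

\begin{theorem}\label{thm:upper}
For all $2\le m<n$, Algorithm 1 runs in expected polynomial time, and its list policy has expected cost
\[
O\Bigl(\frac{\ln n}m+\ln\ln n\Bigr)\cdot\OPT .
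\]
In particular, $\mathrm{Gap}(n,m)=O(\Lambda(n,m))$.
\end{theorem}
\begin{proof}
The program has polynomial size. By Lemmas~\ref{lem:round} and~\ref{lem:lp}, the cost averaged over the levels is $O(\LP)=O(\Lambda)\,\OPT$. Some list costs no more than this average.
\end{proof}

\section{A Matching Family of Instances}\label{sec:lower}
The factor $K$ counts how often $h$ doubles. We now build an instance in which a list pays separately for each doubling. As in \citet{Hwang}, each job size is inversely proportional to the probability of a blockage at that size.

\subsection{Construction}
Let $n$ be large and $2\le m\le n^{1/3}$. In this section and in the proof of Theorem~\ref{thm:lower}, $\eta=n^{-1/10}$. Let $D=1+\lfloor\log_2(h(u_\eta)/h(u_0))\rfloor$, so that $D=\Omega(\Lambda)$ by Lemma~\ref{lem:Q}(iii). Choose $u_0=y_1>\dots>y_D\ge u_\eta$ with $h(y_s)=2^{s-1}h(u_0)$, and put $y_{D+1}=0$. For $1\le s\le D$, define
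\[
\sigma_s=1/h(y_s),\qquad P_s=Q(y_s),\qquad t_s=1/P_s,\qquad U_s=(y_s-y_{s+1})/\sigma_s .
\]
Let $N=\lceil20n^{3/5}\rceil$. Group $s$ has $n_s=\lceil NU_s\rceil$ jobs, each of \emph{mass} $\delta_s=U_s\sigma_s/n_s$. A job $j$ in this group has processing time $t_s\ind{Z_j\ge1}$, where the $Z_j\sim\Poi(\delta_s)$ are independent. All weights are one and all release dates are zero. Groups $s,\dots,D$ together have mass $y_s$.

\subsection{An Adaptive Policy and the Gap}
Let $f_s=\lfloor\sigma_s\rfloor+1$. At time zero, start the jobs one after another in the group order $D,D-1,\dots,1$. Before starting a job of group $s$, count the free machines. If there are at most $f_s$, \emph{switch}: schedule all remaining jobs on these machines alone, as a list in increasing group order.

\begin{theorem}\label{thm:lower}
For all sufficiently large $n$ and all $2\le m\le n^{1/3}$, this instance has at most $n$ jobs. The switching policy costs $O(ND)$, and every list policy costs $\Omega(ND^2)$. Consequently,
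\[
\mathrm{Gap}(n,m)=\Theta\Bigl(\frac{\ln n}m+\ln\ln n\Bigr)\qquad\text{for }2\le m\le n^{1/3}.
\]
\end{theorem}
\begin{proof}[Sketch of Proof]
Protecting one scale requires holding back about $N$ jobs. Each of the last $ND/4$ jobs of a list is therefore exposed to half of the scales, and each scale contributes a constant expected delay. The switching policy pays only $O(N)$ per scale. Appendix~\ref{sec:proofs} proves both estimates.
\end{proof}

\section{Conclusion}\label{sec:conc}
We have determined the adaptivity gap up to a constant factor for $2\le m\le n^{1/3}$, and have given a polynomial-time algorithm that meets the upper bound for all $m\ge2$. The dual bounds show which time scales can be ignored, and the Poisson tail determines how many of the others need separate protection. Our constants are large, and we have not tried to reduce them. We do not settle whether an efficiently computable adaptive policy achieves a constant ratio for all $m$. By Theorem~\ref{thm:lower}, a fixed order cannot do so, even with polynomially many machines.

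\appendix
\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
Put $k=m-1$. Then $Q'(u)=u^ke^{-u}/k!$ and $Q''/Q'=(k-u)/u$. Stirling's bounds give $1/(e\sqrt k)\le Q'(k)=\max Q'\le1/\sqrt{2\pi k}$.

(i) Convexity on $[0,k]$ follows from the formula for $Q''$, and $Q(u)\le\P(\Poi(u)\ge2)\le u^2/2$. Next,
\begin{equation}\label{eq:mills}
\frac1{h(u)}=\int_0^u(1-s/u)^ke^s\,ds ,
\end{equation}
which increases with $u$. For $u<k$, the bound $(1-s/u)^k\le e^{-ks/u}$ gives $uh(u)\ge k-u$. Convexity and $Q(0)=0$ give $uh(u)\ge1$. Finally, $Q(u)\ge\P(\Poi(u)=m)=uQ'(u)/m$.

(ii) The second derivative of $(Q')^2$ is $4(Q')^2[(k-u)^2-k/2]/u^2$, so $(Q')^2$ is convex on $[0,u_0]$. Fix $u\in(0,u_0]$ and let $s_0=Q'(u)/(2Q''(u))$. Then
\[
Q'(u-s)^2\ge Q'(u)^2(1-s/s_0)\qquad\text{for }0\le s\le u.
\]
Taking $s=u$ shows that $s_0\le u$. Integrating the square root over $[0,s_0]$ gives $Q\ge(Q')^2/(3Q'')$, which is equivalent to $(Q^{2/3})''\ge0$. Both consequences follow from $(Q^{2/3})'=\frac23hQ^{2/3}$.

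Write $u_0=k(1-y)$ with $y=(2k)^{-1/2}$. Since $\ln(1-y)+y\ge-2y^2$ for $0\le y\le2^{-1/2}$, we have $Q'(u_0)\ge Q'(k)/e$. Therefore
\[
Q(u_0)\ge\frac{Q'(u_0)\,u_0}{3(k-u_0)}\ge\frac{\sqrt{2k}-1}{3e^2\sqrt k}\ge\frac{\sqrt2-1}{3e^2}>\frac1{64}.
\]

(iii) Let $0<u\le k$ and $s\le u/(2(k-u)+2\sqrt k)$. Then $s/u\le1/2$, and the logarithm of the integrand in \eqref{eq:mills} is at least $-s(k-u)/u-ks^2/u^2\ge-1$. Hence
\begin{equation}\label{eq:hupper}
h(u)\le2e\,(k-u+\sqrt k)/u .
\end{equation}
With (i), this shows that $h(u_0)$ is within a constant factor of $m^{-1/2}$.

Now take $u=u_\eta<u_0$. The Chernoff bound $\eta\le e^{m-u}(u/m)^m$ gives $m-u\le\sqrt{2m\ln(1/\eta)}$ and $u\ge m\eta^{1/m}/e$. By \eqref{eq:hupper},
\[
h(u)=O\bigl(m^{-1/2}\eta^{-1/m}\sqrt{\ln(1/\eta)}\,\bigr),
\]
which is the upper estimate. For the lower estimate, monotonicity of $h$ gives
\[
(u_0-u)h(u)\ge\ln(Q(u_0)/\eta)\ge\tfrac14\ln(1/\eta).
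\]
Part (i) gives $uh(u)\ge u_0-u$. Also $\eta\ge e^{-u}u^m/m!\ge(u/(em))^m$. Together these yield $h(u)^2\ge\eta^{-1/m}\ln(1/\eta)/(4em)$.

(iv) Let $\varphi$ equal $Q^{2/3}$ on $[0,u_0]$, and extend it along its tangent to a convex function on $[0,m]$. We have $m-u_0\le2\sqrt k$ and $\varphi'(u_0)\le\frac83(2\pi k)^{-1/2}$, so $1/16\le\varphi\le4$ on $[u_0,m]$. Thus $Q/64\le\varphi^{3/2}\le512\,Q$ on $[0,m]$. Jensen's inequality gives $\varphi(\frac1t\int_0^tf)\le\frac1t\int_0^t\varphi(f)$. Now apply to $g=\varphi(f)$ Hardy's inequality \citep[Theorem~327]{HLP},
\[
\int_0^\infty\Bigl(\frac1t\int_0^tg\Bigr)^{3/2}dt\le3^{3/2}\int_0^\infty g^{3/2}\qquad(g\ge0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Fix a job $k$. For each level $\theta$, let $Y_j^\theta=X_j$ if $L_j=\theta$, or if $L_j<\theta$ and $X_j\ge\theta$. Otherwise let $Y^\theta_j=0$. Define
\[
F_\theta=\max\Bigl\{t\ge0:\sum\nolimits_{j\ne k}\min\{Y_j^\theta,t\}\ge mt\Bigr\}.
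\]
By concavity, the set in braces is the interval $[0,F_\theta]$. The variable $F_\theta$ is independent of $L_k$. We use it to bound a free time in the sense of \citet{GMZ}.

For $\theta\le L_k$, let $\tau_\theta$ be the latest start time among jobs of level at most $\theta$ that are not behind $k$ in the list. Set $\tau_\theta=0$ if there are none. Suppose that the interval $(\tau_{\theta/2}+\theta,\tau_\theta)$ has length $t>0$. Throughout it, the next job of the list has level $\theta$ and is released, by \eqref{eq:assign}. So all machines are busy with jobs ahead of $k$. Jobs of lower level with $X_j<\theta$ have already finished. Hence $\sum_{j\ne k}\min\{Y_j^\theta,t\}\ge mt$, and $t\le F_\theta$. Summing over levels,
\begin{equation}\label{eq:start}
S_k\le\sum\nolimits_{\theta\le L_k}(\theta+F_\theta).
\end{equation}
Since $\E X_k\le L_k$, it suffices to prove that $\E F_\theta=O(\theta)$.

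Let $f(s)$ equal the left side of \eqref{eq:load} for $s<\theta$, and $\nu_\theta(s)$ for $s\ge\theta$. Then $f\le m$, and for $t\ge\theta$,
\[
\bar f(t):=\frac1t\int_0^tf=\sum\nolimits_j\E\min\{Y_j^\theta/t,1\}.
\]
Given the $Y_j^\theta$, toss an independent coin for each $j\ne k$ with success probability $\min\{Y_j^\theta/t,1\}$. Let $Z$ count the successes. On $\{F_\theta\ge t\}$ the conditional mean of $Z$ is at least $m$, so (F2) gives $\P(F_\theta\ge t)\le2\P(Z\ge m)$.

Unconditionally, the coins are independent and $\E Z\le\bar f(t)$. Thus $\P(Z\ge m)\le64\,Q(\bar f(t))$: use (F1) if $\E Z\le m-1$, and $Q(u_0)\ge1/64$ otherwise. Lemma~\ref{lem:Q}(iv) now gives
\[
\E F_\theta\le\theta+128\int_\theta^\infty Q(\bar f(t))\,dt
\le O(1)\Bigl[\theta+\int_\theta^\infty Q(\nu_\theta(t))\,dt\Bigr].
\]
By \eqref{eq:assign} and Markov's inequality, $\nu_\theta(t)\le n\theta/t$. Use \eqref{eq:psi} and \eqref{eq:risk} up to $t=n^2\theta$, and $Q(u)\le u^2/2$ beyond it. The last integral is then at most $128\theta+2\eta n^2\theta+\theta/2\le129\theta$.
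\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reserve}]
Write $B=B(\rho)$, which is positive because $H$ is continuous and $H(0)>0$. Start with $v=0$. While $\Phi(v)>256B$, perform the following round.

Let $i\ge0$ satisfy $256\cdot4^iB<\Phi(v)\le256\cdot4^{i+1}B$. For each $t$, let $v^t$ be a reserve attaining $a_t(2^{-i}\rho)$, chosen to be the same throughout a cell. Put $G_t=Q_\eta(\mu_t(v))$, and call $t$ \emph{active} if
\begin{equation}\label{eq:active}
G_t>128\,Q(\mu_t(v^t)).
\end{equation}
The other scales contribute at most $128H(2^{-i}\rho)\le128\cdot4^iB<\Phi(v)/2$ to $\Phi(v)$.

An active $t$ has $\mu_t(v)>u_\eta$ and $G_t=Q(\mu_t(v))$. Place it in class $0$ if $\mu_t(v)>u_0$. Otherwise place it in the class $c\in\{1,\dots,K\}$ for which
\[
2^{c-1}\le h(\mu_t(v))/h(u_0)<2^c .
\]
Each class is a finite union of cells. From each nonempty class select one scale $t^*$: a point of the leftmost cell for class $0$, and the largest point for every other class. Let $v'$ be the coordinatewise maximum of $v$ and the selected reserves $v^{t^*}$. Then $w\cdot v'\le w\cdot v+(K+1)2^{-i}\rho$. We claim that
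\begin{equation}\label{eq:drop}
Q(\mu_t(v'))\le e^{-1/2}G_t\qquad\text{for every active }t.
\end{equation}

If $t$ is in class $0$, then $\mu_t(v')\le\mu_{t^*}(v^{t^*})$. By \eqref{eq:active} at $t^*$, we get $Q(\mu_t(v'))\le1/128\le G_t/2$.

Suppose that $t$ is in another class, and let $\delta=\mu_{t^*}(v)-\mu_{t^*}(v')$. By \eqref{eq:active}, the value of $Q$ at $t^*$ falls by a factor of at least $128$. Since $128^{-2/3}<1/3$, inequality \eqref{eq:tangent} gives $\delta\,h(\mu_{t^*}(v))\ge1$. As $t$ and $t^*$ share a class, $\delta\,h(\mu_t(v))\ge1/2$. Because $t\le t^*$,
\[
\mu_t(v)-\mu_t(v')=\sum\nolimits_j(v'_j-v_j)\,p_j(t)\ge\delta .
\]
Lemma~\ref{lem:Q}(i) now gives \eqref{eq:drop}.

The integrand of $\Phi$ increases nowhere, and the active scales carry at least half of $\Phi(v)$. Hence $\Phi(v')\le\frac12(1+e^{-1/2})\Phi(v)<0.81\,\Phi(v)$. Replace $v$ by $v'$. Since $0.81^7<1/4$, each value of $i$ occurs in at most seven rounds. The process therefore stops, with total weight at most $7(K+1)\rho\sum_{i\ge0}2^{-i}$.
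\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lp}]
\emph{Step 1: lower limits on the levels.} For $l\ge0$, let $\rho_l=2^{-l}\sum_jw_j$ and $\beta_l=2^{15}B(\rho_l)$. Let $v^{(l)}$ be the reserve given by Lemma~\ref{lem:reserve} for $\rho_l$. The sequence $\beta_l$ is nondecreasing. Monotonicity of $H$ and Proposition~\ref{prop:dual} give
\[
\sum_l\rho_lB(\rho_l)=\sum_{i,l}2^{-i}\rho_{l+i}H(\rho_{l+i})
\le2\sum_l\rho_lH(\rho_l)\le4\int_0^\infty H\le4\,\OPT .
\]
Take independent Bernoulli variables $\xi_{jl}$ with means $v_j^{(l)}$, independent of everything else, and set $R_j=\beta_0+\sum_l\beta_{l+1}\xi_{jl}$. Then
\begin{equation}\label{eq:R}
\sum\nolimits_jw_j\E R_j\le\rho_0\beta_0+14(K+1)\sum\nolimits_l\rho_l\beta_{l+1}=O(K)\,\OPT .
\end{equation}
Let $v(\theta)$ be the reserve with coordinates $\P(R_j>\theta)$. We claim that
\begin{equation}\label{eq:Rrisk}
128\,\Phi(v(\theta))\le\theta\qquad\text{for all }\theta>0 .
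\end{equation}
If $\theta<\beta_0$, all coordinates equal one and the left side is zero. If $\beta_l\le\theta<\beta_{l+1}$, then $v(\theta)\ge v^{(l)}$, and Lemma~\ref{lem:reserve} bounds the left side by $\beta_l$. If $\theta\ge\sup_l\beta_l$, use $\Phi(v(\theta))\le H(0)=\lim_lH(\rho_l)\le\sup_lB(\rho_l)$.

\emph{Step 2: levels from a policy.} Run any policy of finite cost. Let $\zeta_j$ be further independent variables, uniform on $(0,1)$. Along each machine, in the order in which its jobs start, define $A_j$ and $X_j'$ recursively. Let $A_j$ be the least power of two that is at least $\max\{R_j,r_j+\E X_j\}$ and strictly exceeds $X'_i$ for every earlier job $i$ on that machine. Then set
\[
X'_j=\begin{cases}X_j&\text{if }X_j\ge A_j,\\
A_j\ind{\zeta_j\le X_j/A_j}&\text{otherwise.}\end{cases}
\]
Given the schedule and all processing times, $X'_j$ has conditional mean $X_j$. The sum of $X'_i$ over the predecessors of $j$ thus has mean at most $\E S_j$. It follows that
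\begin{equation}\label{eq:A}
\E A_j\le2(\E R_j+r_j+\E X_j+\E S_j)\le2\E R_j+4\E C_j .
\end{equation}
Define $x_{j\theta}=\P(\min\{A_j,T\}=\theta)$. This satisfies \eqref{eq:assign}.

\emph{Step 3: feasibility.} At $\theta=T$, constraints \eqref{eq:load} and \eqref{eq:risk} hold by the choice of $T$. Let $\theta<T$. At most one job per machine has $A_j\le\theta\le X'_j$, because all later jobs $i$ on that machine have $A_i>\theta$. By (NA), $A_j$ is independent of $(X_j,\zeta_j)$. Hence
\[
\P(A_j\le\theta\le X'_j)=x_{j\theta}\,q_j(\theta)+x_{j,<\theta}\,p_j(\theta),
\]
and summing over $j$ proves \eqref{eq:load}. Since $A_j\ge R_j$, we have $\nu_\theta(t)\le\mu_t(v(\theta))$. Also $\nu_\theta(t)\le m$ for $t\ge\theta$. So \eqref{eq:psi} and \eqref{eq:Rrisk} prove \eqref{eq:risk}.

By \eqref{eq:R} and \eqref{eq:A}, the objective value is at most $O(K)\,\OPT$ plus four times the cost of the policy. Take the infimum over policies.
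\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{Step 1: parameters.} For $s<D$, integration of $h$ over $[y_{s+1},y_s]$ and Lemma~\ref{lem:Q}(ii) give, respectively,
\begin{equation}\label{eq:U}
U_s\le\ln(P_s/P_{s+1})\le2U_s,\qquad\ln(P_s/P_{s+1})\ge\tfrac32\ln2>1 .
\end{equation}
Lemma~\ref{lem:Q}(i) gives $1\le U_D\le m$, $\sigma_s\le y_s$, and $\sigma_1\le\sqrt{2(m-1)}-1$. Thus $U_s\ge1/2$, $t_{s+1}\ge2t_s$, $f_s<m$, and
\[
N/2\le n_s\le2NU_s,\qquad\sigma_s/(2N)\le\delta_s\le\sigma_s/N .
\]
The number of jobs is at most $2N(\ln(1/\eta)+m)$, which is at most $n$ for large $n$. Moreover, $\sum_j\E X_j\le m/\eta\le N$. The probability that some $Z_j$ exceeds one is at most
\begin{equation}\label{eq:collision}
\tfrac12\sum\nolimits_sn_s\delta_s^2\le m\sigma_1/(2N)\le\eta/28 .
\end{equation}

\emph{Step 2: list policies.} Let $k$ be one of the last $\lfloor ND/4\rfloor$ jobs of a list. Let $b_i$ count the jobs of group $i$ from $k$ onward, and put $d_s=\sum_{i\ge s}2^{s-i}b_i/N$. Then $\sum_sd_s\le D/2$, so $d_s\le1$ for at least $D/2$ indices $s$.

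For such an $s$, the jobs ahead of $k$ in groups $s,\dots,D$ have mass at least $y_s-d_s\sigma_s\ge y_s-\sigma_s$. If $m$ of them have positive length, then $S_k\ge t_s$. By \eqref{eq:tangent}, \eqref{eq:collision} and $P_s\ge\eta$,
\[
\P(S_k\ge t_s)\ge Q(y_s-\sigma_s)-\eta/28\ge(3^{-3/2}-1/28)P_s\ge P_s/7 .
\]
With $t_0=0$, we obtain $\E S_k\ge\sum_s(t_s-t_{s-1})\P(S_k\ge t_s)\ge D/28$. Summing over $k$ gives $\Omega(ND^2)$.

\emph{Step 3: the probability of switching.} Let $E_s$ be the event that the policy switches just before a job of group $s$. On this event, write the remaining mass of that group as $V\sigma_s$. Fix $z\in[0,U_s]$ and let $u=y_s-z\sigma_s$. If $E_s$ occurs with $V\ge z$, then a fixed initial segment of the jobs, of mass at most $u$, contains at least $m-f_s$ jobs of positive length. So
\[
\P(E_s,\ V\ge z)\le\P(\Poi(u)\ge m-f_s).
\]
If $\sigma_s\ge1$, then $f_s\le2\sigma_s$. Add an independent $\Poi(f_s)$ variable. By (F2) and Lemma~\ref{lem:Q}(i), the right side is at most $2Q(u+f_s)\le2P_se^{2-z}$. If $\sigma_s<1$, then $f_s=1$. By Lemma~\ref{lem:Q}(i) and (ii), the right side is
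\[
Q(u)+Q'(u)\le Q(u)+P_s^{2/3}Q(u)^{1/3}/\sigma_s\le2P_se^{-z/3}/\sigma_s .
\]
In both cases, integrating over $z$ gives
\begin{equation}\label{eq:switch}
\E\bigl[(1+V)^2\,\mathbf 1_{E_s}\bigr]=O\bigl(P_s\max\{1,\sigma_s\}/\sigma_s\bigr).
\end{equation}

\emph{Step 4: the cost of switching.} Since $f_D<m$, at least one job starts before a switch. On $E_s$, the last such job belongs to group $s$ or $s+1$, and the check before it did not trigger a switch. The number $f$ of free machines therefore satisfies $f\ge\max\{1,\sigma_s/2\}$.

After the switch, a job starts no later than $1/f$ times the total length of the jobs ahead of it in the new list. These lengths are independent of the past. So the conditional expectation of $\sum_jS_j$ is at most $1/f$ times the sum, over the remaining jobs $j$, of $\E X_j$ times the number of jobs behind $j$.

Group $s$ has at most $2NV$ remaining jobs and contributes at most $2Nt_s\sigma_sV^2$ to this sum. For $i<s$, let $\lambda_i=\ln(P_i/P_s)$. By \eqref{eq:U} and Lemma~\ref{lem:Q}(ii),
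\[
\lambda_i\ge s-i,\qquad\sum\nolimits_{i\le l<s}U_l\le\lambda_i,\qquad
t_i=t_se^{-\lambda_i},\qquad\sigma_i\le\sigma_se^{2\lambda_i/3}.
\]
Group $i$ thus contributes at most
\[
t_iU_i\sigma_i\cdot2N(V+\lambda_i)
\le2Nt_s\sigma_s\,\lambda_i(V+\lambda_i)e^{-\lambda_i/3}
=O\bigl(Nt_s\sigma_s(1+V)e^{-(s-i)/6}\bigr).
\]
Summing over the groups, the conditional expectation of $\sum_jS_j$ is
\[
O\bigl(Nt_s\sigma_s(1+V)^2/\max\{1,\sigma_s\}\bigr).
\]
By \eqref{eq:switch} and $t_sP_s=1$, each event $E_s$ contributes $O(N)$ to $\E\sum_jS_j$. If there is no switch, all jobs start at time zero. Adding $\sum_j\E X_j\le N$ gives a total cost of $O(ND)$.

We conclude that $\mathrm{Gap}(n,m)=\Omega(D)=\Omega(\Lambda)$ for large $n$. For bounded $n$ the same estimate follows from $\mathrm{Gap}(n,m)\ge1$. Theorem~\ref{thm:upper} supplies the matching upper bound.
\end{proof}

\begin{thebibliography}{99}
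\bibitem[Antoniadis et~al.(2025)]{AHSU} A.~Antoniadis, R.~Hoeksma, K.~Schewior, and M.~Uetz. Stochastic scheduling with Bernoulli-type jobs through policy stratification. arXiv:2505.03349, 2025.
\bibitem[von Aspern et~al.(2026)]{ASV} M.~von Aspern, A.~S. Schulz, and E.~Vairo. Via a new LP relaxation: Stronger performance guarantees for WSEPT, and an LP-based proof of Kawaguchi \& Kyan. arXiv:2611.30731, 2026.
\bibitem[Balseiro and Brown(2019)]{BB} S.~R. Balseiro and D.~B. Brown. Approximations to stochastic dynamic programs via information relaxation duality. \emph{Operations Research}, 67(2):577--597, 2019.
\bibitem[Brown et~al.(2010)]{BSS} D.~B. Brown, J.~E. Smith, and P.~Sun. Information relaxations and duality in stochastic dynamic programs. \emph{Operations Research}, 58(4):785--801, 2010.
\bibitem[Eberle et~al.(2019)]{EFMM} F.~Eberle, F.~Fischer, J.~Matuschke, and N.~Megow. On index policies for stochastic minsum scheduling. \emph{Operations Research Letters}, 47(3):213--218, 2019.
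\bibitem[Gupta et~al.(2023)]{GMZ} A.~Gupta, B.~Moseley, and R.~Zhou. Minimizing completion times for stochastic jobs via batched free times. In \emph{SODA}, 2023. arXiv:2208.13696.
\bibitem[Hardy et~al.(1952)]{HLP} G.~H. Hardy, J.~E. Littlewood, and G.~P\'olya. \emph{Inequalities}. Cambridge University Press, second edition, 1952.
\bibitem[Hoeffding(1956)]{Hoeffding} W.~Hoeffding. On the distribution of the number of successes in independent trials. \emph{Annals of Mathematical Statistics}, 27(3):713--721, 1956.
\bibitem[Hwang(2026)]{Hwang} J.~Hwang. A QPTAS for stochastic scheduling of Bernoulli jobs. arXiv:2610.11481, 2026.
\bibitem[Im et~al.(2015)]{IMP} S.~Im, B.~Moseley, and K.~Pruhs. Stochastic scheduling of heavy-tailed jobs. In \emph{STACS}, pages 474--486, 2015.
\bibitem[Jiang et~al.(2017)]{JAP} D.~R. Jiang, L.~Al-Kanj, and W.~B. Powell. Monte Carlo tree search with sampled information relaxation dual bounds. arXiv:1704.05963, 2017.
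\bibitem[Jogdeo and Samuels(1968)]{JS} K.~Jogdeo and S.~M. Samuels. Monotone convergence of binomial probabilities and a generalization of Ramanujan's equation. \emph{Annals of Mathematical Statistics}, 39(4):1191--1195, 1968.
\bibitem[M\"ohring et~al.(1999)]{MSU} R.~H. M\"ohring, A.~S. Schulz, and M.~Uetz. Approximation in stochastic scheduling: The power of LP-based priority policies. \emph{Journal of the ACM}, 46(6):924--942, 1999.
\bibitem[Moseley et~al.(2026)]{MPUZ} B.~Moseley, K.~Pruhs, M.~Uetz, and R.~Zhou. Minimizing completion times of stochastic jobs on parallel machines is hard. arXiv:2601.17425, 2026.
\bibitem[Rothkopf(1966)]{Rothkopf} M.~H. Rothkopf. Scheduling with random service times. \emph{Management Science}, 12(9):707--713, 1966.
\bibitem[Skutella et~al.(2016)]{SSU} M.~Skutella, M.~Sviridenko, and M.~Uetz. Unrelated machine scheduling with stochastic processing times. \emph{Mathematics of Operations Research}, 41(3):851--864, 2016.
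\end{thebibliography}
\end{document}
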